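\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\SOL}{\operatorname{SOL}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\Lamp}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}

\title{Optimal measure couplings for lamplighter,\\ Baumslag--Solitar and SOL groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Delabie, Koivisto and Tessera proved that lamplighters, solvable Baumslag--Solitar groups and lattices in SOL are exponentially measure equivalent. We find the best integrability of a coupling for every pair of these groups: in each direction it is either $L^\infty$ or exponential. All lamplighters turn out to be $L^\infty$ measure equivalent, so this relation does not imply quasi-isometry, even among amenable groups. We also show that all these groups are exponentially orbit equivalent. Finally, we answer a question of the same authors by constructing a mutually cobounded $L^\infty$ coupling between any two groups $\BS(m,n)$ with $1<m<n$.
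\end{abstract}

\tableofcontents

\section{Introduction}

Gromov's measure equivalence (ME) is a measured counterpart of quasi-isometry. By the Ornstein--Weiss theorem it cannot tell two infinite amenable groups apart, but it starts to detect geometry once its cocycles are required to be integrable. For a given pair of groups one then wants to construct couplings that are as integrable as possible, and to prove that nothing better exists. We do both for the solvable groups studied in \cite{DKT}, and we solve the problem on non-amenable Baumslag--Solitar groups raised there.

\subsection{Quantitative measure equivalence}

We use the terminology of \cite{DKLMT,DKT}. Let $G$ and $H$ have finite symmetric generating sets $S_G$ and $S_H$. A \textbf{measure subgroup coupling} from $G$ to $H$ is a standard measure space $\Omega$ with commuting, free, measure preserving actions of $G$ and $H$, together with fundamental domains $X_G$ and $X_H$, where $X_H$ has finite positive measure. It is an \textbf{ME coupling} if $X_G$ also has finite measure, and an \textbf{orbit equivalence (OE) coupling} if $X_G=X_H$. It is \textbf{mutually cobounded} if each domain is covered by finitely many translates of the other.

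The cocycle $\alpha\colon G\times X_H\to H$ is defined by $\alpha(g,x)*g*x\in X_H$, and $\beta\colon H\times X_G\to G$ is defined likewise. We say that $\alpha$ is
\begin{itemize}
\item \emph{$\varphi$-integrable} if $\int\varphi(\delta|\alpha(s,x)|)\,dx<\infty$ for some $\delta>0$ and all $s\in S_G$;
\item \emph{$\exp^\diamond$-integrable} if for every $\eps>0$ there are $\delta,C>0$ with $\int e^{\delta|\alpha(g,x)|}dx\le Ce^{\eps|g|}$ for all $g\in G$;
\item \emph{bounded}, or $L^\infty$, if $|\alpha(s,\cdot)|$ is essentially bounded for all $s\in S_G$.
\end{itemize}
Two groups are $L^\infty$ ME if they have an ME coupling with both cocycles bounded.

\subsection{Motivation: the class $\M$}

Let $\M$ consist of the lamplighters $\Lamp_k=\Z/k\Z\wr\Z$ and the groups $\BS(1,k)$, for $k\ge2$, and of the groups $\SOL_A=\Z^2\rtimes_A\Z$, where $A\in\operatorname{SL}_2(\Z)$ has an eigenvalue $\lambda>1$. Groups from different families are not quasi-isometric, and the $\SOL_A$ form one quasi-isometry class. Within each of the first two families, the groups with parameters $k$ and $l$ are quasi-isometric exactly when $k$ and $l$ are powers of a common integer \cite{EFW,FM}.

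Delabie, Koivisto and Tessera \cite{DKT} showed that any two groups in $\M$ have a mutually cobounded ME coupling with $\exp^\diamond$-integrable cocycles. The cocycle can be taken bounded from $\Lamp_k$ to $\BS(1,k)$ \cite[Theorem 8.1]{DKLMT} and from $\Lamp_k$ to $\SOL_A$ \cite{DKT}. Is the exponential optimal? The isoperimetric obstruction of \cite{DKLMT} is of no help, since these groups share the same profile. Two amenable groups are quasi-isometric if and only if they have a mutually cobounded $L^\infty$ coupling \cite{Sha,Sau}. Whether $L^\infty$ ME alone implies quasi-isometry is recorded in \cite{Hyp} as unknown, even for amenable groups.

\subsection{Main results}

For $G,H\in\M$, write $G\preceq H$ if $G$ is a lamplighter, or $H$ is some $\SOL_A$, or $G=\BS(1,k)$ and $H=\BS(1,l)$ with $k,l$ powers of a common integer.

\begin{theorem}\label{thm:main}
Let $G,H\in\M$.
\begin{enumerate}
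\item[(i)] There is an ME coupling from $G$ to $H$ with $\exp^\diamond$-integrable cocycles, such that $\alpha$ is bounded if $G\preceq H$ and $\beta$ is bounded if $H\preceq G$.
\item[(ii)] If $G\not\preceq H$, there is $a>0$ such that every measure subgroup coupling from $G$ to $H$ satisfies $\int e^{a|\alpha(s,x)|}dx=\infty$ for some $s\in S_G$. In particular $\alpha$ is never $\varphi$-integrable when $\log\varphi(t)/t\to\infty$.
\end{enumerate}
\end{theorem}

Part (ii) assumes neither coboundedness nor any condition on $\beta$. The optimal integrability is thus given by the following table, and one coupling attains it in both directions.
\[
\begin{array}{c|ccc}
\text{from}\ \backslash\ \text{to}&\Lamp_l&\BS(1,l)&\SOL_{A'}\\ \hline
\Lamp_k&L^\infty&L^\infty&L^\infty\\
\BS(1,k)&\exp&L^\infty\text{ if }\frac{\log k}{\log l}\in\Q,\text{ otherwise }\exp&L^\infty\\
\SOL_A&\exp&\exp&L^\infty
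\end{array}
\]

\begin{corollary}\label{cor:Linfty}
Two groups in $\M$ are $L^\infty$ ME if and only if they are quasi-isometric or are both lamplighters. In particular $\Lamp_2$ and $\Lamp_3$ are $L^\infty$ ME and not quasi-isometric.
\end{corollary}

A \emph{regular map} is a Lipschitz map with fibres of bounded cardinality; coarse embeddings are examples. The next statement extends the results of Farb--Mosher \cite{FM} on quasi-isometries and of Nairne \cite{Nai} on quasi-isometric embeddings.

\begin{corollary}\label{cor:regular}
If there is a regular map $\BS(1,k)\to\BS(1,l)$, where $k,l\ge2$, then $k$ and $l$ are powers of a common integer.
\end{corollary}

We also upgrade the couplings of \cite{DKT} to orbit equivalences.

\begin{theorem}\label{thm:OE}
Any $G,H\in\M$ have an OE coupling with $\exp^\diamond$-integrable cocycles. If $H=\SOL_A$, then $\alpha$ can be taken bounded.
\end{theorem}

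By Theorem \ref{thm:main}(ii), the exponential is optimal here too whenever $G\not\preceq H$. One question is left open. The bounded couplings between $\Lamp_2$ and $\Lamp_3$ cannot be mutually cobounded, and we do not determine the best integrability of a cocycle out of a lamplighter when mutual coboundedness is imposed.

\subsection{Non-amenable Baumslag--Solitar groups}

The groups $\BS(m,n)$ with $1<m<n$ are all quasi-isometric by Whyte \cite{Why01}. They are all ME by a recent theorem of Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel \cite{GPTTW}, which carries no integrability condition. Forester \cite{For} had earlier found some incommensurable pairs that are virtually uniform lattices in a common group. It is asked in \cite{DKT} whether all these groups are $L^p$ ME, or even $\exp^\diamond$ ME. More is true.

\begin{theorem}\label{thm:BS}
Any two groups $\BS(m,n)$ with $1<m<n$ have a mutually cobounded ME coupling with bounded cocycles.
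\end{theorem}

This implies both of the theorems just quoted, and the proof uses neither. Kida showed that these groups are not ME to $\BS(m,m)$ \cite{Kid}, and Bowen showed that $L^1$ ME preserves growth \cite{Aus}. Together with Corollary \ref{cor:Linfty} and \cite{FM,Why01}, it follows that \emph{two groups $\BS(m,n)$ with $1\le m\le n$ are $L^\infty$ ME if and only if they are quasi-isometric.}

\subsection{Organisation}

Section \ref{sec:prelim} sets up notation. In \S\ref{sec:OE} we build orbit equivalences from a randomised form of the digit maps of \cite{DKLMT,DKT}, using Hall's theorem as in \cite{Why99}. In \S\ref{sec:lamp} we make cocycles on lamplighters bounded by means of a Lipschitz extension theorem of Lang and Schlichenmaier. The obstruction occupies \S\ref{sec:boundary} and \S\ref{sec:area}. Its outline (heights, boundary maps, measures of balls) is modelled on the quasi-isometric rigidity proofs of \cite{FM,EFW}, including Cooper's appendix to \cite{FM}, but the tools are ergodic. The results on $\M$ are assembled in \S\ref{sec:proofs}. Theorem \ref{thm:BS} is proved in \S\ref{sec:BS}. There the geometric model comes from \cite{Why01}, while edge slides and the use of a circle factor to discretise heights appear in \cite{GPTTW}. Our task is to keep every move bounded.

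\section{Preliminaries}\label{sec:prelim}

Word metrics are left-invariant. The letter $C$ denotes constants that may change from line to line.

\subsection{Cocycles as random maps}

A \emph{cocycle from $G$ to $H$} will mean a measure preserving right action of $G$ on a standard probability space $(X,\mu)$, together with a measurable family of maps $f_x\colon G\to H$ satisfying
\[f_x(gg')=f_x(g)\,f_{xg}(g').\]
We write $\PP$ and $\E$ for probability and expectation, and often omit $x$. When the groups are countable they act on $\Omega=X\times H$: the group $H$ by left multiplication, and $G$ by $g^{-1}*(x,q)=(xg,qf_x(g))$. Every measure subgroup coupling has this form, with $X_H=X\times\{e\}$ and $\alpha(g,x)=f_x(g^{-1})^{-1}$. We use five standard facts.

\begin{enumerate}
\item[(C1)] \emph{Composition.} If $f'$ is a cocycle defined on $H$ over $X'$, then $f'_{x'}\circ f_x$ is a cocycle over $X\times X'$, for the action $(x,x')g=(xg,x'f_x(g))$.

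\item[(C2)] \emph{Lattices.} Let $G$ be a uniform lattice in $\bG=\bigsqcup_{\gamma\in G}\gamma D$, with $D$ Borel and relatively compact. Define $[g]\in G$ by $g\in[g]D$. Then $(d,g)\mapsto[dg]$ is a cocycle from $\bG$ to $G$ over $D\cong G\backslash\bG$.

\item[(C3)] \emph{Bijections.} If every $f_x$ is bijective, then $X\times\{e\}$ is also a fundamental domain for $G$. We get an OE coupling whose other cocycle is $f_x^{-1}$, for the action $xq=xf_x^{-1}(q)$.

\item[(C4)] \emph{Properness.} Call $f$ \emph{proper} if there is a measurable $\rho\colon X\to\{1,2,\dots\}$ such that $g\mapsto(f_x(g),\rho(xg))$ is injective for a.e.\ $x$. The cocycle of a measure subgroup coupling is proper: number the $G$-translates of $X_G$, and let $\rho(x)$ be the number of the one containing $(x,e)$.

\item[(C5)] \emph{Quasi-isometries.} Suppose that $G$ is torsion-free and every $f_x$ is an $L$-quasi-isometry. Then $\Omega$ is a mutually cobounded $L^\infty$ coupling. Indeed, for each $(x,q)$ the set of $g$ with $|qf_x(g)|\le L$ is finite and non-empty. So $G$ acts freely with a fundamental domain $X_G\subset X\times B_H(L)$, and the element that moves $(x,q)$ into $X_G$ has length at most $C(1+|q|)$. Conversely, in a mutually cobounded $L^\infty$ coupling the $f_x$ are uniform quasi-isometries: a Lipschitz coarse inverse sends $q$ to the $g$ with $g^{-1}*(x,q^{-1})\in X_G$.
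\end{enumerate}

\begin{lemma}\label{lem:amenable}
Let a countable amenable group $G$ act on $(X,\mu)$ as above, and by shifts on $Z^G$, where $Z$ is compact metrisable. Let $E\subset X\times Z^G$ be an invariant Borel set whose fibres $E_x$ are closed and non-empty. Then $E$ carries an invariant probability measure projecting to $\mu$.
\end{lemma}
\begin{proof}
The probability measures on $E$ projecting to $\mu$ form an invariant convex weak-$*$ compact subset of the dual of $L^1(X,C(Z^G))$. It is non-empty by measurable selection, so it contains a fixed point.
\end{proof}

\subsection{The groups of $\M$ as lattices}

Each $G\in\M$ has the form $\Lambda\rtimes\langle t\rangle$, where $\Lambda$ is a uniform lattice in an abelian group $V=V_1\times V_2$. So $G$ is a uniform lattice in the unimodular group $\bG=V\rtimes\langle t\rangle$. The data are as follows.
\begin{itemize}
\item For $\Lamp_k$: $V_1=(\Z/k\Z)((s^{-1}))$, $V_2=(\Z/k\Z)((s))$, $t$ multiplies by $s$, and $\lambda=k$.
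\item For $\BS(1,k)$: $V_1=\R$, $V_2=\Q_k$ (the $k$-adic numbers), $t$ multiplies by $k$, and $\lambda=k$.
\item For $\SOL_A$: $V_1$ and $V_2$ are the eigenlines of $A$ for $\lambda$ and $\lambda^{-1}$.
\end{itemize}
Conjugation by $t$ multiplies the usual norm by $\lambda$ on $V_1$ and by $\lambda^{-1}$ on $V_2$. Each $V_i$ is either $\R$ or \emph{ultrametric}. In the second case a closed ball of radius $\lambda^j$ has Haar measure $\lambda^j$ and splits into $\lambda$ balls of radius $\lambda^{j-1}$, called its children. The Haar measure of a set $E$ is written $|E|$.

For $g=v_1v_2t^n$ put $p_i(g)=v_i$ and $h(g)=n\log\lambda$. The formula $g\cdot v=p_i(gv)$ defines an action of $\bG$ on $V_i$ by similarities, of ratio $e^{h(g)}$ on $V_1$ and $e^{-h(g)}$ on $V_2$. Up to multiplicative and additive constants,
\begin{equation}\label{eq:length}
|g|\asymp|h(g)|+\log(1+|p_1g|)+\log(1+|p_2g|).
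\end{equation}
For a second group $H\in\M$ we write $W_i$ and $l$ in place of $V_i$ and $\lambda$, and keep the letters $p_i$ and $h$. As each level of $h$ in $H$ projects onto the same lattice of $W_1\times W_2$, we have
\begin{equation}\label{eq:count}
\#\{q\in H:\ |h(q)|\le r,\ |p_iq-z_i|\le r_i\ (i=1,2)\}\le C(1+r)r_1r_2
\end{equation}
for all $z_i\in W_i$ and $r_i\ge1$.

\section{Construction of an orbit equivalence coupling}\label{sec:OE}

\begin{lemma}\label{lem:digits}
For $G\in\M$ and $i\in\{1,2\}$, there are a probability space $O_i$ with a measure preserving $G$-action and maps $\pi_o\colon V_i\to\R$, $o\in O_i$, such that:
\begin{enumerate}
\item $\pi_o$ is $1$-Lipschitz, fixes $0$, and is an isomorphism of measure spaces;
\item $\pi_o(g\cdot v)=\pi_o(g\cdot0)+e^{\pm h(g)}\pi_{og}(v)$, with the sign $+$ for $i=1$ and $-$ for $i=2$;
\item for all $r,s>0$, we have $\pi_o^{-1}([-s,s])\subset B(0,r)$ with probability at least $1-Cs/r$.
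\end{enumerate}
\end{lemma}
\begin{proof}
If $V_i=\R$, take the identity. Otherwise order the children of every ball uniformly and independently at random. This gives a random total order $o$ on $V_i$ whose law is $G$-invariant. Let $\pi_o(v)$ be the signed measure of the order interval from $0$ to $v$. Then (2) is clear. Each ball maps onto an interval of the same measure, and distinct balls of equal radius give intervals with disjoint interiors. The position of $0$ in the image of $B(0,\lambda^j)$ is uniformly distributed. This gives (3) and almost sure surjectivity, hence also (1).
\end{proof}

\begin{proposition}\label{prop:bijection}
Let $G\in\M$ and $\Gamma=\SOL_A$. There is a bounded cocycle $u$ from $G$ to $\Gamma$, consisting of bijections, such that
\begin{equation}\label{eq:tail}
\PP\big(|u^{-1}(\gamma)|>C(1+|\gamma|+r)\big)\le Ce^{-r}\qquad(\gamma\in\Gamma,\ r\ge0).
\end{equation}
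If $G=\SOL_{A'}$, then $u^{-1}$ is bounded too.
\end{proposition}
\begin{proof}
Let $S=\R^2\rtimes\R$, where $s\in\R$ acts by $\operatorname{diag}(e^s,e^{-s})$. Lebesgue measure on $S$ is bi-invariant. For $o\in O=O_1\times O_2$, let $\pi_o\colon V\to\R^2$ be the product of the two maps of Lemma \ref{lem:digits}. Then
\[\Pi_o(g)=\big(\pi_o(p_1g,p_2g),\,h(g)\big)\]
is a cocycle from $G$ to $S$, and $\Pi_o(g)$ stays in a compact set depending only on $g$.

Let $P$ be a bounded fundamental domain for $\Lambda$ in $V$. The sets $g\cdot P$, for $g\in G$ of a given height, partition $V$. Hence the tiles
\[\tau_o(g)=\pi_o(g\cdot P)\times[h(g),h(g)+\log\lambda),\qquad g\in G,\]
partition $S$ up to null sets, and all have volume $|P|\log\lambda$. Moreover $\tau_o(g)\subset\Pi_o(g)Q$ for a fixed compact set $Q$. After rescaling $\R^2$, we can embed $\Gamma$ in $S$ as a uniform lattice of covolume $|P|\log\lambda$. Write $S=\bigsqcup_{\gamma\in\Gamma}\gamma D$ with $D$ bounded, and put $Z=Q\overline D^{-1}$.

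Given a coset $z\in S/\Gamma$, join $g\in G$ to all the points of $z\cap\Pi_o(g)Z$. This bipartite graph is locally finite, and $g$ is joined to $s\in z$ whenever $\tau_o(g)$ meets $sD$. The two tilings have tiles of the same volume, so Hall's condition holds on both sides. There is therefore a bijection $m\colon G\to z$ with $w(g):=\Pi_o(g)^{-1}m(g)\in Z$ for all $g$.

The group $G$ acts on $O\times S/\Gamma$ by $(o,z)g=(og,\Pi_o(g)^{-1}z)$, preserving the product probability measure. The triples $(o,z,w)$ obtained from such bijections form an invariant subset of $O\times S/\Gamma\times Z^G$, with closed fibres by local finiteness. Equip it with a measure given by Lemma \ref{lem:amenable}. Then
\[u(g)=m(e)^{-1}m(g)=w(e)^{-1}\Pi_o(g)w(g)\]
is a bounded cocycle consisting of bijections $G\to\Gamma$.

If $u(g)=\gamma$, then $\Pi_o(g)\in Z\gamma Z^{-1}$. So $|h(g)|\le C(1+|\gamma|)$, and both coordinates of $\pi_o(p_1g,p_2g)$ are at most $s=e^{C(1+|\gamma|)}$ in absolute value. By Lemma \ref{lem:digits}(3), outside an event of probability $Ce^{-r}$ we have $|p_ig|\le se^r$ for $i=1,2$. Now \eqref{eq:length} gives \eqref{eq:tail}. If $G=\SOL_{A'}$, then $\pi_o$ is the identity and $|p_ig|\le s$ always.
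\end{proof}

\section{Bounded cocycles on lamplighters}\label{sec:lamp}

A metric space has \emph{Nagata dimension at most $1$} if there is $C$ such that, for every $s>0$, it has a cover by sets of diameter at most $Cs$ in which every set of diameter at most $s$ meets at most two members. We need the following case of the extension theorem of Lang and Schlichenmaier \cite[\S1]{LS}.

\begin{theorem}\label{thm:LS}
Let $Y$ have Nagata dimension at most $1$, and let $Y'$ be a complete geodesic space. There is $C$ such that every $R$-Lipschitz map from a subset of $Y$ to $Y'$ extends to a $CR$-Lipschitz map $Y\to Y'$.
\end{theorem}

Lamplighters have Nagata dimension at most $1$ \cite{BDL}. To see this for $s\ge1$, cut $\Z$ into intervals $I$ of length $m=\lfloor s\rfloor+1$. Put two elements in the same member if their lamplighters stand in the same $I$ and their lamps agree outside the $m$-neighbourhood of $I$. A set of diameter at most $s$ involves at most two intervals, and meets one member for each. For $s<1$, use singletons.

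\begin{proposition}\label{prop:lamp}
Let $G=\Lamp_k$ and let $H$ be any finitely generated group. Suppose they have an ME coupling in which $\alpha$ is $\exp^\diamond$-integrable. Then they have an ME coupling in which the cocycle from $G$ to $H$ is bounded. If $\beta$ was bounded or $\exp^\diamond$-integrable, so is the new cocycle from $H$ to $G$.
\end{proposition}
\begin{proof}
Write $\Omega=X\times H$, with cocycle $f$. By Markov's inequality,
\[\PP(|f(g)|>R|g|)\le Ce^{(1-\delta R)|g|}.\]
For large $R$ the sum of these probabilities over $g\ne e$ is less than $1$. So
\[X'=\{x:\ |f_x(g)|\le R|g|\text{ for all }g\in G\}\]
has positive measure. Replacing $X$ by $X'G$, we may assume that $A_x=\{g:xg\in X'\}$ is never empty. By the cocycle identity, $f_x$ is $R$-Lipschitz on $A_x$.

Apply Theorem \ref{thm:LS} with the Cayley graph of $H$ as target, and round to a nearest vertex. We obtain $L$, independent of $x$, such that $f_x|_{A_x}$ has an $L$-Lipschitz extension $\bar f\colon G\to H$. Such an extension is determined by $x$ and by its increments
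\[w(g)=\big(\bar f(g)^{-1}\bar f(gs)\big)_{s\in S_G}\in Z=B_H(L)^{S_G}.\]
Let $E\subset X\times Z^G$ be the set of all pairs $(x,w)$ arising in this way. Its fibres are closed. It is invariant, because $f_x(g)^{-1}\bar f(g\,\cdot)$ is an $L$-Lipschitz extension of $f_{xg}|_{A_{xg}}$. Equip $E$ with a measure given by Lemma \ref{lem:amenable}.

The space $\tilde\Omega=E\times H$, defined by the cocycle $f_x$, projects onto $\Omega$ equivariantly and preserving the measure. As fundamental domain for $G$ we take the preimage of $X_G$. It has finite measure, and the corresponding cocycle is the pull-back of $\beta$. For $\tilde x=(x,w)\in E$ put $\theta(\tilde x)=\bar f(e)$. As fundamental domain for $H$ we take $\{(\tilde x,\theta(\tilde x)^{-1}):\tilde x\in E\}$. The corresponding cocycle is
\[\theta(\tilde x)^{-1}f_x(g)\,\theta(\tilde xg)=\bar f(e)^{-1}\bar f(g),\]
which has length at most $L|g|$.
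\end{proof}

\section{Boundary maps of integrable cocycles}\label{sec:boundary}

In this section and the next, $G,H\in\M$, and $f$ is a proper cocycle from $G$ to $H$ over an ergodic space $X_0$, with $\E|f(s)|<\infty$ for $s\in S_G$.

\subsection{The drift}

Let $D\subset V$ be a bounded fundamental domain for $\Lambda$, hence for $G$ in $\bG$. By (C1) and (C2),
\[F_x(g)=f_{x_0}([dg]),\qquad x=(x_0,d)\in X=X_0\times D,\]
is a cocycle from $\bG$ to $H$ over an ergodic action. Put $\rho(x)=\rho(x_0)$, $\eta=h\circ F$ and $P_i=p_i\circ F$. By properness,
\begin{equation}\label{eq:proper}
\{g:\ F_x(g)=q,\ \rho(xg)\le N\}\ \text{ meets $V$, and each $V_i$, in measure at most }CN,
\end{equation}
since this set lies in at most $N$ left translates of $D$.

Fix a compact symmetric set $K\subset\bG$ containing every $g$ with $|h(g)|\le\log\lambda$ and $|p_1g|,|p_2g|\le2\lambda$. Let $M(x)=C\max_{\gamma\in[DK]}|f_{x_0}(\gamma)|$, an integrable function. If $C$ is large enough, \eqref{eq:length} gives, for $g'\in gK$,
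\begin{equation}\label{eq:step}
\begin{gathered}
|\eta(g')-\eta(g)|\le M(xg),\\
|P_1(g')-P_1(g)|\le e^{\eta(g)+M(xg)},\qquad|P_2(g')-P_2(g)|\le e^{-\eta(g)+M(xg)}.
\end{gathered}
\end{equation}

Each $V_i$ is contracted by $t$ or by $t^{-1}$. By Mautner's lemma, a $t$-invariant vector of $L^2(X)$ is then $\bG$-invariant, so $t$ acts ergodically. Define the \emph{drift} $c$ by $\E\,\eta(t)=c\log\lambda$. Exchanging $W_1$ and $W_2$, which changes the sign of $h$ on $H$, we may assume $c\ge0$. The situation remains symmetric under exchanging the indices $1$ and $2$ in both groups and replacing $t$ by $t^{-1}$. By Birkhoff's theorem almost every $x$ is \emph{regular}, meaning that
\[\eta_x(t^n)=cn\log\lambda+o(|n|)\quad\text{and}\quad M(xt^n)=o(|n|)\qquad\text{as }|n|\to\infty.\]

For $u\in V_1$ and $y\in V_2$ of norm at most $1$, put $u_n=t^nut^{-n}$ and consider the loop
\[\gamma_n\colon\quad e\to t^n\to u_nt^n\to u_n\to u_ny\to u_nyt^n\to yt^n\to y\to e.\]
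It consists of four vertical segments, each made of $n$ steps $t^{\pm1}$, joined by four single steps in $K$. Since the action preserves $\mu$, the increments along each segment have the same law as along $e,t,\dots,t^n$. So for each $\eps>0$, with probability tending to $1$ uniformly in $u$ and $y$,
\begin{equation}\label{eq:good}
|\eta(g)-ch(g)|\le\eps n\quad\text{and}\quad M(xg)\le\eps n\qquad\text{for every vertex $g$ of }\gamma_n.
\end{equation}

The next lemma is a volume count, in the spirit of Bowen's appendix to \cite{Aus}.

\begin{lemma}\label{lem:spread}
Let $u$ and $y$ be uniform in the unit balls, with $u,y,x$ independent. For $0\le\theta<1$ and any measurable maps $z_n\colon X\to W_1$,
\[\PP\big(|P_1(u_ny)-z_n(x)|\le\lambda^{\theta n}\big)\longrightarrow0.\]
Moreover $c\ge1$.
\end{lemma}
\begin{proof}
Assume \eqref{eq:good}. Summing \eqref{eq:step} along $\gamma_n$ from $e$ to $u_ny$ gives
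\[|P_1(u_ny)|\le(2n+2)\lambda^{cn}e^{2\eps n},\qquad|P_2(u_ny)|\le(2n+2)e^{2\eps n},\]
and we have $|\eta(u_ny)|\le\eps n$. If also $|P_1(u_ny)-z_n(x)|\le\lambda^{\theta n}$, then by \eqref{eq:count} the element $F(u_ny)$ lies in a set of size at most $Cn^2e^{2\eps n}\lambda^{\theta n}$ that depends only on $x$ and $n$. Now $u_ny$ is uniform in a subset of $V$ of measure at least $\lambda^n$. By \eqref{eq:proper}, the probability in the statement is at most
\[o(1)+\PP(\rho>N)+CNn^2e^{2\eps n}\lambda^{(\theta-1)n}.\]
Take $\eps$ small, let $n\to\infty$, and then let $N\to\infty$. If $c<1$, the bound on $P_1(u_ny)$ contradicts this for $z_n=0$ and $c<\theta<1$.
\end{proof}

\subsection{The boundary maps}

Since $c>0$, for regular $x$ the estimates \eqref{eq:step} show that the limits
\[\xi_1(x)=\lim_{n\to-\infty}P_1(t^n),\qquad\xi_2(x)=\lim_{n\to+\infty}P_2(t^n)\]
exist. They also give $|\xi_2(xt^j)|\le\sum_{m\ge j}e^{\eta(t^j)-\eta(t^m)+M(xt^m)}\le e^{o(|j|)}$, and the same bound for $\xi_1$. We may therefore add to \eqref{eq:good} the conditions
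\begin{equation}\label{eq:good2}
|\xi_1(xg)|,\ |\xi_2(xg)|\le e^{\eps n}\qquad\text{for every vertex $g$ of }\gamma_n.
\end{equation}
For $v\in V_i$ such that $xv$ is regular, put $b_i^x(v)=F_x(v)\cdot\xi_i(xv)\in W_i$. This is defined almost surely for each fixed $v$, and hence almost surely for almost every $v$.

\begin{lemma}\label{lem:boundary}
For all $g\in\bG$ and $v\in V_i$, almost surely
\begin{equation}\label{eq:equiv}
b_i^x(p_ig)=F_x(g)\cdot\xi_i(xg),\qquad b_i^x(g\cdot v)=F_x(g)\cdot b_i^{xg}(v).
\end{equation}
For almost every $v$ in the unit ball of $V_i$, almost surely $b_i(v)\ne b_i(0)$.
\end{lemma}
\begin{proof}
By symmetry take $i=1$. Write $g=v_1v_2t^m$. The point $F_x(g)\cdot\xi_1(xg)$ is the limit of $P_1(v_1v_2t^n)$ as $n\to-\infty$, and $b_1(v_1)$ is the limit of $P_1(v_1t^n)$. For very negative $n$ we have $t^{-n}v_2t^n\in K$, so these two sequences differ by at most $e^{\eta(v_1t^n)+M(xv_1t^n)}$. This tends to $0$ when $xv_1$ is regular. That proves the first identity, and the second follows by applying the first to $gv$.

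Take $u,y$ as in Lemma \ref{lem:spread}. If $b_1(u_n)=b_1(0)$ and \eqref{eq:good}, \eqref{eq:good2} hold, then $|P_1(u_ny)-b_1(0)|\le e^{2\eps n}$. So $\PP(b_1(u_n)=b_1(0))\to0$ by Lemma \ref{lem:spread}. By \eqref{eq:equiv} with $g=t^n$, this probability equals $\PP(b_1(u)=b_1(0))$ for every $n$.
\end{proof}

From now on we fix $u\in V_1$ with $|u|\le1$ such that $\Delta(x):=|b_1^x(u)-b_1^x(0)|>0$ almost surely. By \eqref{eq:equiv},
\begin{equation}\label{eq:Delta}
|b_1^x(u_n)-b_1^x(0)|=e^{\eta(t^n)}\Delta(xt^n),\qquad\Delta(x)=e^{\eta(v)}\Delta(xv)\quad(v\in V_2).
\end{equation}
We shall use the mass transport identity, valid for measurable $\Phi\ge0$:
\begin{equation}\label{eq:MTP}
\E\int_{V_2}\Phi(x,v)\,dv=\E\int_{V_2}\Phi(xv,-v)\,dv.
\end{equation}

\begin{proposition}\label{prop:Haar}
Suppose that $c=1$ and that $W_2$ is ultrametric. Then $b_2^x$ pushes Haar measure to $\kappa(x)$ times Haar measure, where $0<\kappa(x)<\infty$ almost surely. For every $g\in\bG$, almost surely
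\begin{equation}\label{eq:kappa}
\kappa(xg)=e^{h(g)-\eta(g)}\kappa(x).
\end{equation}
\end{proposition}
\begin{proof}
Let $\nu^x$ be the push-forward measure. By \eqref{eq:equiv}, $\nu^{xg}(E)=e^{h(g)}\nu^x(F_x(g)\cdot E)$, so \eqref{eq:kappa} will follow from the first assertion.

\emph{Step 1: $\nu^x$ is finite on balls.} Put $d_x(v,v')=\Delta(x)|b_2^x(v)-b_2^x(v')|$. By \eqref{eq:equiv} and \eqref{eq:Delta}, $d_x(v+v',v+v'')=d_{xv}(v',v'')$. Let $A\subset X$ be the set where $\rho$, $|\xi_1|$, $|\xi_2|$, $\Delta$ and $1/\Delta$ are all at most $N$. By \eqref{eq:MTP},
\[\E\big[1_A(x)\,|\{v:d_x(0,v)\le R\}|\big]=\E|U_x|,\qquad U_x=\{v:\ xv\in A,\ d_x(0,v)\le R\}.\]
For almost all $v,v'\in U_x$, the element $q=F(v)^{-1}F(v')$ satisfies
\[e^{h(q)}=\frac{\Delta(xv)}{\Delta(xv')},\qquad q\cdot\xi_1(xv')=\xi_1(xv),\qquad|q\cdot\xi_2(xv')-\xi_2(xv)|=\frac{d_x(v,v')}{\Delta(xv)}\le2RN.\]
So $h(q)$, $p_1q$ and $p_2q$ are bounded in terms of $N$ and $R$. By \eqref{eq:count} and \eqref{eq:proper}, so is $|U_x|$. As $N$ and $R$ are arbitrary, Step 1 follows.

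\emph{Step 2: the density.} By the differentiation theorem for Radon measures on $W_2$, for $\nu^x$-almost every $z$ the ratios $l^j/\nu^x(B(z,l^j))$ are finite and have a finite limit as $j\to-\infty$. This property holds for $(x,b_2^x(v))$ if and only if it holds for $(xv,\xi_2(xv))$. By Fubini's theorem it therefore holds almost surely at $z=\xi_2(x)$. Put
\[Y_j(x)=\frac{l^j}{\nu^x(B(\xi_2(x),l^j))}\in(0,\infty),\qquad Y=\lim_{j\to-\infty}Y_j.\]
With $\sigma_n=\eta(t^n)-n\log\lambda$ and $m_n=\eta(t^n)/\log l\in\Z$, we have
\[Y_j(xt^n)=e^{\sigma_n}Y_{j-m_n}(x),\]
and $m_n\to\infty$. Since $c=1$, the $\sigma_n$ are Birkhoff sums of an integrable function of mean zero. Atkinson's recurrence theorem \cite{Atk} then says that almost every point $x$ of any measurable set $A'$ has infinitely many $n\ge1$ with $xt^n\in A'$ and $|\sigma_n|\le1$. Taking $A'=\{Y_0\ge\delta\}$ and letting $\delta\to0$ shows that $Y>0$ almost surely. Consequently
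\[\frac{Y_j(xt^n)}{Y(xt^n)}=\frac{Y_{j-m_n}(x)}{Y(x)}\longrightarrow1.\]
The law of the left side does not depend on $n$, so $Y_j=Y$ almost surely, for all $j\in\Z$.

By Fubini's theorem again, for $\nu^x$-almost every $z$ the ratio $\nu^x(B(z,l^j))/l^j$ does not depend on $j$. Any two points have the same large balls, so it does not depend on $z$ either. Call it $\kappa(x)$. Every ball of radius $l^j$ now has mass $0$ or $\kappa(x)l^j$, so all children of a ball of positive mass have positive mass. Hence $\nu^x$ is $\kappa(x)$ times Haar measure.
\end{proof}

\section{An area inequality}\label{sec:area}

We now assume in addition that $G$ is not a lamplighter, so that $V_1$ or $V_2$ is $\R$, and that $\E e^{4M}<\infty$. The idea is that $\gamma_n$ bounds a disc of area $O(\lambda^n)$, whereas its image encloses an area given by the boundary maps.

\begin{lemma}\label{lem:area}
There is $C$ such that, for all $y\in V_2$ with $|y|\le1$ and all $s>0$,
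\[\limsup_{n\to\infty}\PP\big(|b_1(u_n)-b_1(0)|\cdot|b_2(y)-b_2(0)|>s\lambda^n\big)\le Cs^{-2}.\]
\end{lemma}
\begin{proof}
\emph{Filling the loop.} We claim that the cycle $\gamma_n$ is the sum of the boundaries of at most $C\lambda^n$ triangles $(g,g',g'')$ with $g',g''\in gK$. Suppose that $V_1=\R$. For $0\le j\le n$ and $y'\in\{0,y\}$, join $y't^j$ to $u_ny't^j$ by the horizontal path that cuts $[0,u_n]$ into $N_j=\lceil\lambda^{n-j}\rceil$ equal parts. For $j=n$ these paths are the two top steps of $\gamma_n$. The strip between the paths at levels $j$ and $j+1$ is filled by $N_j+N_{j+1}$ such triangles, by merging the two subdivisions in order. The strip between the two paths at level $0$ is filled by $2N_0$ triangles. Summing proves the claim. The case $V_2=\R$ is the same, with top and bottom exchanged.

\emph{Upper bound.} For real functions $\phi,\psi$ on $\bG$ define
\[I(\phi,\psi)=\sum_{(g,g')}\tfrac12\big(\phi(g)+\phi(g')\big)\big(\psi(g')-\psi(g)\big),\]
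where the sum runs over the steps of $\gamma_n$. This form is bilinear and antisymmetric, and each summand changes sign when the step is reversed. We take $\phi=|P_1-b_1(0)|$ and $\psi=|P_2-b_2(0)|$. The corresponding sum around a triangle is
\[\tfrac12\big[(\phi(g')-\phi(g))(\psi(g'')-\psi(g))-(\phi(g'')-\phi(g))(\psi(g')-\psi(g))\big].\]
By \eqref{eq:step} its absolute value is at most $e^{2M(xg)}$, because the factors $e^{\pm\eta(g)}$ cancel. The triangles do not depend on $x$. Hence $\|I(\phi,\psi)\|_{L^2(X)}\le C\lambda^n$.

\emph{Lower bound.} Assume \eqref{eq:good} and \eqref{eq:good2}. Put $\Delta_1=|b_1(u_n)-b_1(0)|$ and $\Delta_2=|b_2(y)-b_2(0)|$. On the vertices of $\gamma_n$ write $\phi=\phi_0+\phi_1$ and $\psi=\psi_0+\psi_1$, where
\[\phi_0(g)=|b_1(p_1g)-b_1(0)|,\qquad\psi_0(g)=|b_2(p_2g)-b_2(0)|.\]
By \eqref{eq:equiv}, $|P_1(g)-b_1(p_1g)|\le e^{ch(g)+2\eps n}$ and $|P_2(g)-b_2(p_2g)|\le e^{-ch(g)+2\eps n}$. The same bounds then hold for $|\phi_1(g)|$ and $|\psi_1(g)|$ respectively. Using \eqref{eq:step} on a top step and on a bottom step, we also get $\Delta_1\le3\lambda^{cn}e^{2\eps n}$ and $\Delta_2\le3e^{2\eps n}$.

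The function $\psi_0$ changes only along the two bottom steps, and $\phi_0$ only along the two top steps. Therefore
\[I(\phi_0,\psi_0)=\Delta_1\Delta_2,\qquad|I(\phi_1,\psi_0)|\le6e^{4\eps n},\qquad|I(\phi_0,\psi_1)|=|I(\psi_1,\phi_0)|\le6e^{4\eps n}.\]
Each of the $4n+4$ steps contributes at most $2\lambda^ce^{4\eps n}$ to $I(\phi_1,\psi_1)$. With $\eps=\frac15\log\lambda$, we conclude that $\Delta_1\Delta_2\le|I(\phi,\psi)|+\lambda^n$ with probability tending to $1$. The lemma follows from Chebyshev's inequality.
\end{proof}

\begin{proposition}\label{prop:rigid}
If $W_i$ is ultrametric, then so is $V_i$, and $\lambda$ and $l$ are powers of a common integer.
\end{proposition}
\begin{proof}
By symmetry take $i=2$.

\emph{Step 1: $c=1$.} Choose $y$ in the unit ball with $b_2(y)\ne b_2(0)$ almost surely. By \eqref{eq:Delta}, the product in Lemma \ref{lem:area} is $e^{\eta(t^n)}\Delta(xt^n)|b_2(y)-b_2(0)|$. The last two factors are positive and their laws do not depend on $n$. So the lemma gives $c\le1$. By Lemma \ref{lem:spread} we have $c=1$, and Proposition \ref{prop:Haar} applies.

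\emph{Step 2: a continuity estimate.} Put $\delta_x(v,v')=\kappa(x)|b_2^x(v)-b_2^x(v')|$. By \eqref{eq:equiv} and \eqref{eq:kappa},
\begin{equation}\label{eq:scaling}
\delta_x(g\cdot v,g\cdot v')=e^{-h(g)}\delta_{xg}(v,v').
\end{equation}
For any $y$ with $|y|\le1$, the product in Lemma \ref{lem:area} equals $\lambda^n(\Delta/\kappa)(xt^n)\,\delta_x(0,y)$. Choose $a>0$ with $\PP(\Delta/\kappa>a)\ge1/2$. By ergodicity of $t$,
\[\tfrac12\PP(\delta(0,y)>s)\le\lim_{N\to\infty}\frac1N\sum_{n=1}^N\PP\big((\Delta/\kappa)(xt^n)>a,\ \delta_x(0,y)>s\big)\le C(as)^{-2}.\]
Write $v\sim v'$ if $\delta_x(v,v')\le1$. By \eqref{eq:scaling} we obtain
\begin{equation}\label{eq:kolmogorov}
\PP(v\not\sim v')\le C|v-v'|^2\qquad(v,v'\in V_2).
\end{equation}
Since $W_2$ is ultrametric, $\sim$ is an equivalence relation. The class $\mathcal C_x$ of $0$ is the preimage of a ball, so $|\mathcal C_x|=\kappa(x)l^j\le1$ for some $j=j(x)\in\Z$.

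\emph{Step 3: $V_2$ is ultrametric.} If $V_2=\R$, cutting $[0,v]$ into $N$ equal parts gives $\PP(v\not\sim0)\le C|v|^2/N$ for all $N$. Then $\mathcal C_x$ is conull in $\R$, contradicting $|\mathcal C_x|\le1$.

\emph{Step 4: $\mathcal C_x$ is a finite union of balls.} Let $r(x)$ be the largest radius $\lambda^{-j}\le1$ such that $B(0,\lambda^{-j})\subset\mathcal C_x$ up to a null set, and let $r(x)=0$ if there is none. Fix $j\ge0$. Choose a base point in every sub-ball of $B(0,\lambda^{-j})$, taking $0$ for the ball itself. By \eqref{eq:kolmogorov}, the probability that some sub-ball and one of its children have inequivalent base points is at most
\[\sum_{m\ge j}\lambda^{m+1-j}\,C\lambda^{-2m}\le C\lambda^{-2j}.\]
By the Borel--Cantelli lemma, each fixed $v\in B(0,\lambda^{-j})$ is almost surely equivalent to the base points of all small enough balls containing it. Fubini's theorem now gives $\PP(r<\lambda^{-j})\le C\lambda^{-2j}$. Thus $r>0$ almost surely and $\E[1/r]<\infty$.

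Up to a null set, $\mathcal C_x$ is therefore partitioned by the maximal balls of radius at most $1$ that it essentially contains. The one containing $v$ has measure $r(xv)$. By \eqref{eq:MTP}, their expected number is
\[\E\int_{\mathcal C_x}\frac{dv}{r(xv)}=\E\,\frac{|\mathcal C_x|}{r(x)}<\infty.\]

\emph{Step 5: conclusion.} By Step 4, $|\mathcal C_x|$ is almost surely rational, and hence so is $\kappa(x)$. Some value of $\kappa$ thus has positive probability. By Poincar\'e recurrence there is $n\ge1$ such that $\kappa(xt^n)=\kappa(x)$ with positive probability. Then \eqref{eq:kappa} gives $\lambda^n=e^{\eta(t^n)}\in l^{\Z}$.
\end{proof}

\section{Proofs of the results on $\M$}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:OE}]
A tail bound of the form \eqref{eq:tail} implies $\exp^\diamond$-integrability. So if $H=\SOL_A$, the theorem follows from Proposition \ref{prop:bijection} and (C3). In general, take independent cocycles $u\colon G\to\Gamma$ and $u'\colon H\to\Gamma$ as in that proposition. By (C1) and (C3), $f=u'^{-1}\circ u$ is a cocycle consisting of bijections. Since $|u(g)|\le C|g|$, conditioning on $u$ shows that $f$ satisfies a bound of the form \eqref{eq:tail}. So does $f^{-1}=u^{-1}\circ u'$, by symmetry.
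\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) If one or both groups are lamplighters, start from Theorem \ref{thm:OE} and apply Proposition \ref{prop:lamp} once for each lamplighter. If neither is a lamplighter and one is some $\SOL_A$, use Proposition \ref{prop:bijection}. There remain $\BS(1,k)$ and $\BS(1,l)$. If $k^i=l^j$ with $i,j\ge1$, both contain $\BS(1,k^i)$ with finite index, which gives a bounded coupling. Otherwise use Theorem \ref{thm:OE}.

(ii) Suppose that $G\not\preceq H$, so that $G$ is not a lamplighter and $H$ is not some $\SOL_A$. By (C4) it suffices to find $a$ such that no proper cocycle $f$ has $\E e^{a|f(s)|}<\infty$ for all $s\in S_G$. Suppose that $f$ does. Passing to an ergodic component, we are in the setting of \S\ref{sec:boundary}. If $a$ is large enough in terms of $(G,S_G)$ and $(H,S_H)$, H\"older's inequality gives $\E e^{4M}<\infty$, and Proposition \ref{prop:rigid} applies. If $H$ is a lamplighter, both $V_i$ are then ultrametric, so $G$ is a lamplighter. If $H=\BS(1,l)$, then $G=\BS(1,k)$ with $k$ and $l$ powers of a common integer. Both conclusions contradict $G\not\preceq H$.
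\end{proof}

Corollary \ref{cor:Linfty} is immediate from Theorem \ref{thm:main} and the quasi-isometry classification of $\M$.

\begin{proof}[Proof of Corollary \ref{cor:regular}]
Let $G=\BS(1,k)$ and $H=\BS(1,l)$. A regular map shows that, for some $L$ and $N$, there is an injective map $(f,\rho)\colon G\to H\times\{1,\dots,N\}$ such that $f$ is $L$-Lipschitz and $f(e)=e$. These pairs form a compact space, on which $g$ acts by $(f,\rho)\mapsto(f(g)^{-1}f(g\,\cdot),\rho(g\,\cdot))$. An invariant probability measure gives a bounded proper cocycle. By the proof of Theorem \ref{thm:main}(ii), $G\preceq H$.
\end{proof}

\section{Non-amenable Baumslag--Solitar groups}\label{sec:BS}

Write $B\approx B'$ if the two groups have a mutually cobounded $L^\infty$ coupling. By (C1) and (C5), this is an equivalence relation on finitely generated torsion-free groups.

\subsection{Trees with heights}

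A finite list of pairs of integers $1\le p_i\le q_i$ defines the torsion-free group
\[B=\langle z,t_i\mid t_iz^{p_i}t_i^{-1}=z^{q_i}\rangle.\]
Let $\chi\colon B\to\R$ be the homomorphism with $\chi(z)=0$ and $\chi(t_i)=-\log(q_i/p_i)$. The Bass--Serre tree $T$ has vertex set $T^0=B/\langle z\rangle$ and height function $h(g\langle z\rangle)=\chi(g)$. At each vertex, $p_i$ edges of colour $i$ go up by $\log(q_i/p_i)$ and $q_i$ go down by that amount. A pair $(1,1)$ contributes two horizontal edges. Note that when all vertices of a tree have the same list of height increments, this list determines the tree and its heights, up to isomorphism and an additive constant.

Let $\mathcal X(T,h)$ be the graph on $T^0\times\R$ in which $(v,s)$ and $(v',s')$ are adjacent when $d(v,v')\le1$ and $|s-s'|\le\min(e^{-h(v)},e^{-h(v')})$. Let $\bB$ be the locally compact group of maps $(v,s)\mapsto(\sigma v,e^{-r}s+r')$, where $r,r'\in\R$ and $\sigma$ is an automorphism of $T$ with $h\circ\sigma=h+r$. It acts on $\mathcal X(T,h)$ by automorphisms. A subset of $\bB$ is relatively compact if and only if it moves the base point $o=(\langle z\rangle,0)$ by a bounded amount.

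Let $z$ act on $\R$ by $s\mapsto s+1$, and $t_i$ by $s\mapsto q_is/p_i$. This embeds $B$ in $\bB$. The action of $B$ on $\mathcal X(T,h)$ is free and metrically proper, with fundamental domain $\{\langle z\rangle\}\times[0,1)$. Hence $B$ is a uniform lattice in $\bB$, and $g\mapsto go$ is a quasi-isometry (see also \cite{Why01,CV}).

A \emph{modification} of $T$ consists of a probability space $Y$ with a measure preserving $B$-action and a measurable family of trees $T_y$, heights $h_y$ and surjections $\iota_y\colon T^0\to T_y^0$, such that:
\begin{itemize}
\item for some $L$, every $\iota_y$ is an $L$-quasi-isometry with $|h_y\circ\iota_y-h|\le L$;
\item for each $g\in B$, the map $\iota_{yg}(v)\mapsto\iota_y(gv)$ is a well-defined isomorphism $T_{yg}\to T_y$ that adds $\chi(g)$ to heights.
\end{itemize}

\begin{lemma}\label{lem:modif}
Let $B'$ be another group of this type, with tree $(T',h')$. If $T$ has a modification in which every $(T_y,h_y)$ is isomorphic to $(T',h')$ up to an additive constant, then $B\approx B'$.
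\end{lemma}
\begin{proof}
The maps $\Phi_y(v,s)=(\iota_yv,s)$ are uniform quasi-isometries from $\mathcal X(T,h)$ to $\mathcal X_y=\mathcal X(T_y,h_y)$. Indeed, $\Phi_y$ and the map defined by any section of $\iota_y$ are uniformly Lipschitz and coarsely inverse to each other. Each $g\in B$ induces an isomorphism $g_y\colon\mathcal X_{yg}\to\mathcal X_y$ with $g_y\Phi_{yg}=\Phi_yg$.

Choose measurably isomorphisms $j_y\colon\mathcal X_y\to\mathcal X(T',h')$, each the product of a tree isomorphism and a dilation of $\R$, sending $\Phi_y(o)$ to the base point $o'$. Then $k_y(g)=j_yg_yj_{yg}^{-1}$ is a cocycle from $B$ to $\bB'$, and $k_y(g)o'=j_y\Phi_y(go)$. Compose it with the cocycle from $\bB'$ to $B'$ given by (C2). The result is a cocycle from $B$ to $B'$ consisting of uniform quasi-isometries, and (C5) applies.
\end{proof}

\subsection{Folding and sliding}

Fix $2\le p<q$ and $2\le p'<q'$. Let $[a,b,c]$ denote the group defined by $a$ copies of $(p,q)$, $b$ copies of $(p',q')$ and $c$ copies of $(1,1)$. Thus $\BS(p,q)=[1,0,0]$.

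\begin{lemma}\label{lem:fold}
We have $[1,0,0]\approx[q,0,0]$.
\end{lemma}
\begin{proof}
Put $n_0=q-p$ and $n_1=p$. We mark some edges of $T$ with symbols $E_0,E_1,E_0',E_1'$. The marks around one vertex follow one of the patterns below, with the marked edges in uniformly random positions.
\begin{center}
\begin{tabular}{l|c|l|l}
vertex&probability&marked down edges&marked up edges\\ \hline
centre&$1/(q+1)$&$n_0$ of $E_0$, $n_1$ of $E_1$&none\\
ordinary&$n_0/(q+1)$&one $E_0'$&none\\
special, $i\in\{0,1\}$&$pn_i/(q(q+1))$&one $E_1'$&one $E_i$, one $E_i'$
\end{tabular}
\end{center}
The probabilities sum to $1$. A given down edge carries $E_i$ with probability $n_i/(q(q+1))$, and the same is true for $E_i'$. A given up edge has these same probabilities. So the laws at adjacent vertices agree on their common edge, and they glue to a Markov random field on $T$. Its law is invariant under $\BS(p,q)$.

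At each special vertex, fold its two marked up edges together. Folds turn trees into trees, so the quotient $T_y$ is a tree, and it inherits the heights. Each vertex of $T_y$ is a class made of one centre, $q-p$ ordinary vertices and $p$ special vertices. Such a class has diameter at most $4$, so the quotient map is a uniform quasi-isometry. Its number of down edges is $(q+1)q-q=q^2$, and its number of up edges is $(q+1)p-p=qp$. So $T_y$ is the tree of $[q,0,0]$, and Lemma \ref{lem:modif} applies.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $a\ge1$.
\begin{enumerate}
\item We have $[a+1,b,c]\approx[a,b,c+q]$.
\item If $c\ge p$, then $[a,b,c]\approx[a,b,c+q-p]$.
\item There is $b_0\ge1$ with the following property. If $b_0$ divides $b$ and $c$ is large enough in terms of $b$, then $[1,b,c]\approx[1,0,c']$ for some $c'\ge c$ with $c'\equiv c\pmod{q-p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
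Call the edges of the first colour $(p,q)$ \emph{red}. Suppose we move ends of non-red edges by bounded distances within their red components. The result is a tree, since contracting the red components gives the same tree as before. The identity on vertices is bi-Lipschitz.

All our moves are built from one operation. Suppose that every vertex of a red component carries exactly $N$ selected ends of non-red edges, where $p$ divides $N$. To \emph{lift} these ends, each vertex deals its own evenly among its $p$ upper red neighbours. Afterwards every vertex of the component carries $Nq/p$ of them. We make the choices equivariant by using independent uniform labels on the edges of $T$. In each case we conclude by Lemma \ref{lem:modif}.

(1) Lift the lower ends of the edges of another colour $(p,q)$. There are $p$ of them at each vertex. These edges become horizontal, and each vertex carries $2q$ of their ends.

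(2) Lift both ends of all edges in $p$ of the horizontal colours. These edges remain horizontal, and the number of their ends at each vertex goes from $2p$ to $2q$.

(3) Put $\ell=\log(q/p)$, $\ell'=\log(q'/p')$, $m_0=\lfloor\ell'/\ell\rfloor$ and $b_0=2(q-p)p^{m_0+1}$. Add to the probability space a uniform point $\omega\in\R/\ell\Z$, with the action $\omega g=\omega-\chi(g)$. Define new heights by
\[h_\omega(v)=\max\{r\in\omega+\ell\Z:\ r\le h(v)\}.\]
Then $0\le h-h_\omega<\ell$ and $h_\omega(gv)=h_{\omega g}(v)+\chi(g)$, as required of a modification.

Call \emph{sheets} the components of the forest of red and horizontal edges. The function $h-h_\omega$ is constant on each sheet, so these edges keep their height increments. An edge of type $(p',q')$ with lower end $v$ now rises by $m\ell$, where
\[m=\lfloor(h(v)-h_\omega(v)+\ell')/\ell\rfloor\in\{m_0,m_0+1\}\]
depends only on the sheet of $v$. In each sheet, lift the lower ends of these edges $m$ times. This is possible because there are $bp'$ of them at each vertex and $p^m$ divides $b$. All non-red edges are now horizontal for $h_\omega$, and the horizontal degree in the sheet is
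\[2c+bq'+bp'(q/p)^m.\]
The two possible values differ by $2j(q-p)$, where $j=bp'q^{m_0}/(2p^{m_0+1})$ is an integer. Assume that $c\ge jp$. In the sheets with $m=m_0$, lift both ends of all edges in $jp$ of the original horizontal colours. Both ends of such an edge lie in the same sheet, so it stays horizontal, and the degree in these sheets increases by $2j(q-p)$. Every vertex now has horizontal degree $2c'$, where
\[c'=c+\frac b2\big(q'+p'(q/p)^{m_0+1}\big).\]
We have obtained the tree of $[1,0,c']$. Since $b_0$ divides $b$, the difference $c'-c$ is a multiple of $q-p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BS}]
Take $(p',q')=(2,3)$. It suffices to show that $\BS(p,q)\approx\BS(2,3)$. By Lemma \ref{lem:fold} and Lemma \ref{lem:slide}(1) and (2),
\[\BS(p,q)\approx[1,0,c]\quad\text{whenever }c\ge q(q-1)\text{ and }c\equiv q(q-1)\pmod{q-p}.\]
Both lemmas also hold with the roles of $(p,q)$ and $(2,3)$ exchanged. In that case the congruence is vacuous, so $\BS(2,3)\approx[0,1,c]$ for all $c\ge6$.

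Let $b=b_0$ be given by Lemma \ref{lem:slide}(3), and let $a$ be the corresponding integer with the roles exchanged. Choose $c$ large, with $c+(a-1)q\equiv q(q-1)\pmod{q-p}$. By Lemma \ref{lem:slide}(1) and (3), for suitable $c'$ and $c''$,
\begin{align*}
[a,b,c]&\approx[1,b,c+(a-1)q]\approx[1,0,c']\approx\BS(p,q),\\
[a,b,c]&\approx[a,1,c+3(b-1)]\approx[0,1,c'']\approx\BS(2,3).\qedhere
\end{align*}
\end{proof}

\end{document}
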